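\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rn}{\R^n}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\W}{W^{\vec m}_p}
\newcommand{\supp}{\operatorname{supp}}

\title[Trace norms of bounded depth]
{On the trace problem for anisotropic Sobolev spaces:\\
norms of bounded depth on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Traces of Sobolev spaces, anisotropic spaces, Whitney's problem,
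bounded depth, extrapolation, spectral sparsification}
\subjclass[2020]{46E35}

\begin{document}

\begin{abstract}
Functions in the anisotropic Sobolev space $\W(\Rn)$ are restricted to an
arbitrary finite set $E$, for any $p\in\,]1,\infty[\,$ for which the space embeds into the
continuous functions. The trace norm is shown to be equivalent to the
$\ell_p$-norm of at most $C\#E$ linear functionals, each of which involves
only a bounded number of points. All constants are independent of $E$.
The same is proved for the homogeneous spaces $L^{m,p}(\Rn)$ with $mp>n$.
This answers a question of Fefferman, Israel and Luli in all orders and
dimensions. A criterion for traces on infinite sets follows, and so does the
existence of sparse matrices that are spectrally equivalent to the inverses of Sobolev kernel
matrices. The proof combines weighted sup-norm estimates on trees,
extrapolation by a minimax argument, and spectral sparsification.
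\end{abstract}

\maketitle

\section{Introduction}

Trace spaces enter the theory of parabolic equations as the spaces of
admissible data. Suppose that $u$ is to satisfy
\begin{equation}
 \partial_tu-\Delta u=F\quad\text{in }\Omega,\qquad u=f\quad\text{on }E,
\end{equation}
where $\Omega$ is open in space-time and $E$ is, say, its parabolic boundary.
In the $L_p$-theory one looks for $u$ in the anisotropic Sobolev space
$W^{2,1}_p$. The first thing to know is therefore the least norm $\|f\|_E$ of a
function in this space that equals $f$ on $E$.

For a lateral or an initial hyperplane, Johnsen and Sickel \cite{JS} identified the
trace spaces in the scale of quasi-homogeneous Lizorkin--Triebel spaces with
mixed norms. For unmixed Sobolev spaces the answer is a Besov space, so that
$\|f\|_E^p$ is an integral of $p$-th powers of $f$ and its finite differences.
A discrete relative concerns points $x_0<\dots<x_k$ on the line, $k\ge m$. There
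\begin{equation}\label{line-eq}
 \inf\Bigl\{\int_\R|u^{(m)}|^p\,dx\Bigm| u(x_i)=f(x_i)\text{ for all }i\Bigr\}
 \sim\sum_{i=0}^{k-m}(x_{i+m}-x_i)\,\bigl|f[x_i,\dots,x_{i+m}]\bigr|^p,
\end{equation}
with divided differences on the right; cf.\ \cite{Sh21}.
These descriptions have two features in common. They use a list of linear
expressions in $f$ that is fixed in advance by $E$, and each expression involves
a bounded number of points.

\bigskip

We show that a formula with both features exists for \emph{every} finite set in
$\Rn$, in every Sobolev space $\W$ of continuous functions with $1<p<\infty$. As in
\eqref{line-eq}, the number of terms is proportional to the number of points.
The constants do not depend on the set, so infinite sets are reached by exhaustion.

For isotropic spaces and $p>n$, Fefferman, Israel and Luli \cite{FIL} obtained a
formula with $C\#E$ linear functionals. Their functionals are built with the help of
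auxiliary ones, called assists, which may involve arbitrarily many points. They
asked whether the assists can be removed. Apart from the line and from first order
spaces, an affirmative answer was known for second order spaces in the plane. It is due to
Shvartsman \cite{Sh14} for $p>2$ and to Yang, Yuan and Zhao \cite{YYZ} for $1<p<2$.
Theorem~\ref{hom-thm} below gives the answer for all $m$, $n$ and all
$p>\max(1,n/m)$.

We do not construct the functionals from the geometry of $E$. Instead we first
solve the extension problem under a pointwise bound $|Du|\le g$ on the derivatives,
for each majorant $g$ separately. This is a problem about polynomials placed on a tree, and
it is settled by induction on the dimension of the space of polynomials.
A minimax argument then removes the dependence on $g$ and gives an $\ell_p$-formula
with a very large number of terms. Finally, a change of density and interpolation
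reduce the selection of $C\#E$ terms to a known theorem on sums of positive
semidefinite matrices.

\bigskip

The results are stated in Section~\ref{main-sect}. Section~\ref{tools-sect} contains
the notation and the two finite-dimensional theorems on which everything rests.
They are applied to Sobolev spaces in Section~\ref{prfs-sect}, and
Section~\ref{finl-sect} points out what remains open.

\section{Traces of anisotropic Sobolev spaces on arbitrary sets}\label{main-sect}

\subsection{The main theorems}
All functions are real-valued. For $\vec m=(m_1,\dots,m_n)\in\N^n$ we write
\[
 Du=(u,\partial_1^{m_1}u,\dots,\partial_n^{m_n}u),
\]
and $\W=\W(\Rn)$ is normed by the $L_p$-norm of $|Du|$. Thus $W^{2,1}_p$ corresponds to
$\vec m=(2,\dots,2,1)$. We assume throughout that
\begin{equation}\label{p-cnd}
 1<p<\infty,\qquad \frac1{m_1}+\dots+\frac1{m_n}<p .
\end{equation}
Then $\W$ is embedded into the bounded continuous functions, and for $f\colon E\to\R$ we put
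\[
 \|f\|_E=\inf\{\,\|Du\|_p\mid u\in\W,\ u=f\text{ on }E\,\}.
\]
A linear functional $\mu(f)=\sum_{x\in E}\mu_xf(x)$ has \emph{depth} at most $N$ if
at most $N$ of the coefficients $\mu_x$ are non-zero.

\begin{thm}\label{main-thm}
Under \eqref{p-cnd} there are constants $N=N(\vec m)$ and $C=C(\vec m,p)$ with the following
property. For every finite set $E\subset\Rn$ there exist linear functionals
$\mu_1,\dots,\mu_L$ of depth at most $N$, with $L\le C\#E$, such that
\begin{equation}\label{main-eq}
 C^{-1}\|f\|_E^p\le\sum_{i=1}^L|\mu_i(f)|^p\le C\|f\|_E^p
 \qquad\text{for all } f\colon E\to\R .
\end{equation}
\end{thm}

The question in \cite{FIL} concerns the homogeneous space $L^{m,p}(\Rn)$. Its seminorm is
$\sum_{|\alpha|=m}\|\partial^\alpha u\|_p$, and $\|f\|_{L^{m,p}(E)}$ denotes the infimum
of this over all continuous $u\in L^{m,p}(\Rn)$ that extend $f$.

\begin{thm}\label{hom-thm}
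Let $m\in\N$ and $\max(1,n/m)<p<\infty$. For every finite $E\subset\Rn$ there are
$L\le C\#E$ linear functionals $\mu_i$ of depth at most $N$ such that
\[
 C^{-1}\|f\|_{L^{m,p}(E)}^p\le\sum_{i=1}^L|\mu_i(f)|^p\le C\|f\|_{L^{m,p}(E)}^p
 \qquad\text{for all } f\colon E\to\R .
\]
Here $N=N(m,n)$ and $C=C(m,n,p)$.
\end{thm}

Since the constants are uniform, infinite sets are covered as well.

\begin{cor}\label{inf-cor}
Let $E\subset\Rn$ be arbitrary, and let $E_1\subset E_2\subset\cdots$ be finite subsets whose
union is dense in $E$. Let $\mu_{k,i}$ be the functionals of Theorem~\ref{main-thm} for $E_k$.
A continuous $f\colon E\to\R$ is the trace of a function in $\W$ if and only if
$\sup_k\sum_i|\mu_{k,i}(f)|^p<\infty$, and this supremum is equivalent to $\|f\|_E^p$.
\end{cor}

For $p=2$ the result is a statement about matrices. No separation or uniformity of the
points is required in it.

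\begin{cor}\label{ker-cor}
Let $m>n/2$ be an integer, and let $G_{2m}$ be the Bessel (or Mat\'ern) kernel with Fourier transform
$(1+|\xi|^2)^{-m}$. For finite $E\subset\Rn$ put $\mathbf G=(G_{2m}(x-y))_{x,y\in E}$.
There is a matrix $\mathbf B$ with at most $C\#E$ rows, and at most $N$ non-zero entries in each row,
such that
\[
 C^{-1}\mathbf B^{T}\mathbf B\le\mathbf G^{-1}\le C\,\mathbf B^{T}\mathbf B
\]
as quadratic forms. The constants depend only on $m$ and $n$.
\end{cor}

\subsection{Remarks on the scope}
The number of functionals has the optimal order, for \eqref{main-eq} forces $L\ge\#E$.
Within the mixed-norm scale of \cite{JS}, a formula of the type \eqref{main-eq} singles out the
spaces treated here.

\begin{prop}\label{mixed-prop}
Let $1<p_k<\infty$ for all $k$, with $\sum_k(m_kp_k)^{-1}<1$, and let $0<r<\infty$. Suppose that the trace norm of
$W^{\vec m}_{\vec p}(\Rn)$ on every finite set is equivalent to the $\ell_r$-norm of finitely many linear
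functionals of depth at most $N$, with $N$ and the constants independent of the set. Then
$p_1=\dots=p_n=r$.
\end{prop}

Theorem~\ref{main-thm} also applies to the usual spaces of boundary data. Indeed, by
\cite[Thm.~2.5]{JS}, restriction to $x_n=0$ maps $\W$ onto an anisotropic Besov space
with both exponents equal to $p$. Taking $E$ in this hyperplane gives \eqref{main-eq}
for that Besov space.

\begin{rem}[related work]
For $m=1$ and $p>n$ the traces on closed sets were described by Shvartsman \cite{Sh09}. The formula
of \cite{FIL} was preceded by one of Israel \cite{Isr} for $L^{2,p}(\R^2)$, $p>2$. In the
planar results of \cite{Sh14,YYZ} the depth is six, which is optimal by \cite{YYZ}; our $N$ is far larger.
The $C^m$-analogue of Theorem~\ref{main-thm} is due to Fefferman \cite{Fe09} and rests
on his finiteness principle \cite{Fe05}.

Two negative results delimit what can be expected. Bounded linear extension operators cannot in general have bounded
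depth \cite{FIL2}. Nor can the terms $|\mu_i(f)|^p$ be replaced by weighted trace norms of $f$
on subsets of bounded size \cite[Thm.~1.5]{YYZ}.

As for the methods, the tree obtained from the refinement equation for B-splines appears in
\cite[Sect.~3]{YYZ}, where graph sparsification is also used. The induction in
Theorem~\ref{tree-thm} is in the spirit of the work on Lipschitz selections in
\cite{FS}. Its perturbation step resembles Levinson's theorem for ordinary differential equations, and
patching by random cuts is familiar from \cite{LN}. The minimax argument in Theorem~\ref{sparse-thm} belongs
to the circle of ideas around Rubio de Francia's extrapolation and regular operators
\cite{Pis}; the change of density is as in \cite{Wei}.
\end{rem}

\section{Splines, ordered trees and sparse norms}\label{tools-sect}

\subsection{Notation and preliminaries}\label{not-ssect}
As in \cite{JS} we set
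\[
 s=\max(m_1,\dots,m_n),\qquad a_k=s/m_k\ge1,\qquad |\vec a|=a_1+\dots+a_n .
\]
The second condition in \eqref{p-cnd} then reads $s>|\vec a|/p$.

A \emph{box} is a product of bounded intervals $[\alpha,\beta[\,$. For $j\ge0$, $\cD_j$ denotes the
standard grid of boxes with edges $h_{j,k}=2^{-\lfloor ja_k\rfloor}$. Note that
$h_{j+1,k}\le h_{j,k}/2$ and $h_{j,k}^{m_k}\sim2^{-js}$. A box $Q\in\cD_j$ has \emph{level}
$j_Q=j$ and lower corner $x_Q$.

Let $V$ be the space of polynomials of degree less than $m_k$ in $x_k$, for each $k$. For
$Q\in\cD_j$ it carries the Euclidean norm
\[
 |\pi|_Q=\Bigl(\sum_\alpha|2^{-j\alpha\cdot\vec a}\,\partial^\alpha\pi(x_Q)|^2\Bigr)^{1/2}.
\]
This is uniformly equivalent to the maximum, and to the mean value, of $|\pi|$ on any fixed
dilate of $Q$. For a box $B$ with edges $h_k$ and $u\in\W$,
\begin{equation}\label{poinc-eq}
 \inf_{\pi\in V}\int_B|u-\pi|\,dx\le C\sum_{k=1}^nh_k^{m_k}\int_B|\partial_k^{m_k}u|\,dx .
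\end{equation}
To see this, let $\mathcal P_k$ be the orthogonal projection, in the variable $x_k$, onto the polynomials of
degree less than $m_k$. These projections are bounded on $L_1(B)$, and
$I-\mathcal P_1\cdots\mathcal P_n=\sum_k\mathcal P_1\cdots\mathcal P_{k-1}(I-\mathcal P_k)$.
So \eqref{poinc-eq} follows from Taylor's formula in one variable.

Fix an \emph{odd} integer $\nu\ge s+2$, and let $\sigma$ be the convolution of $\nu$ copies of
$\chi_{[0,1]}$. For $Q\in\cD_j$ put
\[
 \theta_Q(x)=\prod_k\sigma\Bigl(\frac{x_k-x_{Q,k}}{h_{j,k}}\Bigr),\qquad
 Q^*=x_Q+\prod_k[0,\nu h_{j,k}[\, .
\]
The $\theta_Q$, $Q\in\cD_j$, form a non-negative partition of unity of class $C^s$. They are polynomials of
degree less than $\nu$ in each variable on each box of $\cD_j$, and
\begin{equation}\label{atom-eq}
 |\theta_Q\pi|+2^{-js}|D(\theta_Q\pi)|\le C|\pi|_Q\,\chi_{Q^*}\qquad(\pi\in V).
\end{equation}
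The identity $\sigma(y)=2^{1-\nu}\sum_{i=0}^\nu\binom\nu i\sigma(2y-i)$ gives
\begin{equation}\label{ref-eq}
 \theta_Q=\sum_{R\in\cD_{j+1}}c_{QR}\theta_R,\qquad c_{QR}\ge0,\qquad
 \sum_{Q\in\cD_j}c_{QR}=1 .
\end{equation}
We call $R$ a \emph{successor} of $Q$ if $c_{QR}>0$. The box $Q^*$ is the union of the $R^*$, where $R$ runs through
the successors of $Q$.

A vector is \emph{$N$-sparse} if it has at most $N$ non-zero entries. Absolute values, powers
and inequalities of vectors and matrices are understood entrywise, unless quadratic forms are mentioned.

\subsection{Fields on ordered trees}
In this subsection $V$ is any real vector space of dimension $d$. Let $T$ be a finite tree with
root $o$. We write $v\preceq w$ if $v$ lies on the path from $o$ to $w$, we let $w^-$ be the parent
of $w$, and we put $T_v=\{w\mid w\succeq v\}$. For each $w\ne o$ a Euclidean norm $|\cdot|_w$ on $V$ is given.
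The same symbol denotes the induced norms on the exterior powers, and a star marks dual norms.

\begin{defn}
Let $K\ge1$. The norms are \emph{$K$-ordered} if $V$ has a basis $e_1,\dots,e_d$ such that the quotients
\[
 n_w(\omega)=\frac{|\omega|_w}{|e_1\wedge\dots\wedge e_k|_w},\qquad\omega\in{\textstyle\bigwedge^k}V,
 \quad 1\le k\le d,
\]
satisfy $n_w(\omega)\le Kn_v(\omega)$ whenever $o\ne v\preceq w$.
\end{defn}

This property is unaffected if each norm is multiplied by an arbitrary positive number.

A \emph{field} is a map $P\colon T\to V$, with increments $\Delta_wP=P_w-P_{w^-}$. There is also given a finite
set $I$ of \emph{observations}; each $i\in I$ consists of a vertex $w_i$ and a functional $\xi_i\in V^*$.
Put $I_v=\{i\mid w_i\succeq v\}$. For data $b\in\R^I$, a field $P$ on $T_v$ and $S\subset I_v$, let
\[
 \cE_S(P,b)=\max\Bigl(\max_{w\succ v}|\Delta_wP|_w,\ \max_{i\in S}|\xi_i(P_{w_i})-b_i|\Bigr).
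\]
Finally, with fields defined on all of $T$, let
\[
 \|b\|_N=\max_{\#S\le N}\ \min_{P_o=0}\cE_S(P,b).
\]

\begin{thm}\label{tree-thm}
There are $N=N(d)$ and $C=C(d,K)\ge1$ such that, for every tree with $K$-ordered norms and every set of
observations, there is a linear map $b\mapsto P$ with $P_o=0$ and
$\cE_I(P,b)\le C\|b\|_N$.
\end{thm}

\begin{proof}
We use induction on $d$. For $d=0$ one can take $N=C=1$. For $d\ge1$ put $e=e_1$ and
\begin{gather*}
 N_0=N(d-1),\quad N_1=(d+1)N_0,\quad N_2=2N_1,\quad N=N_0N_2,\\
 \eta=\frac1{32dK^2},\quad C_1=3C(d-1,5K),\quad\varepsilon=\frac{\eta}{2C_1}.
\end{gather*}
The quotient norms on $\bar V=V/\R e$ are $K$-ordered, since the class of $\omega$ has norm
$|e\wedge\omega|_w/|e|_w$. A field in $\bar V$ that vanishes at the root lifts linearly to such a field in $V$
with increments of the same norms: lift each increment orthogonally to $e$.

For $w\ne o$ set $\|\omega\|_w=\max_{x\succeq w}n_x(\omega)$. These norms decrease along the tree,
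they satisfy $n_w\le\|\cdot\|_w\le Kn_w$, and $\|e\|_w=1$. With $\ell_w=K/|e|_w$ and
$\ell(v,w)=\sum_{v\prec x\preceq w}\ell_x$ one has, for $\pi\in V$ and $v\preceq w$,
\begin{equation}\label{len-eq}
 \|\pi\|_w\le\ell_w|\pi|_w\le K\|\pi\|_w,\qquad
 \|P_w-P_v\|_w\le\ell(v,w)\max_{v\prec x\preceq w}|\Delta_xP|_x .
\end{equation}

\smallskip
\emph{Step 1: a local problem.}
Let $v\ne o$ and $r>0$. Regard $R=\{w\succeq v\mid\ell(v,w)\le\varepsilon r\}$ as a tree with root $v$,
equipped with the set $I'$ of observations placed in it. Suppose $h\in V$ has $\|h-e\|_v\le\eta$, and
\begin{equation}\label{h-cnd}
 \text{for each $S\subset I'$ with $\#S\le N_0$, some field $H$ has $H_v=h$ and }\cE_S(H,0)\le1/r .
\end{equation}
We claim that the theorem holds on $R$ with the constants $N_0$ and $C_1$.

Assume first that there is a single field $H$ on $R$ with
\begin{equation}\label{H-cnd}
 H_v=h,\qquad\cE_{I'}(H,0)\le2C_1/r .
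\end{equation}
Put $H_{v^-}=e$ and $\delta_w=\|\Delta_wH\|_w$. The sum of the $\delta_w$ along any path in $R$ starting at $v$ is at most
$\eta+2C_1\varepsilon=2\eta$. Thus $H_w$ and $H_{w^-}$ are within $2\eta$ of $e$ in $\|\cdot\|_w$. So there are
$\chi_w,\chi'_w\in V^*$, with $\|\cdot\|_w^*$-norms at most $2$, such that
$\chi_w(H_{w^-})=\chi'_w(H_w)=1$. Define
\[
 F_w\pi=\chi_w(\pi)\Delta_wH,\qquad\Pi_w=(I+F_w)\Pi_{w^-},\qquad\Pi_{v^-}=I .
\]
Then $\Pi_w$ is invertible and $\Pi_we=H_w$.

The norms $|\pi|'_w=|\Pi_w\pi|_w$ are $5K$-ordered. Indeed, $F_w$ has operator norm at most
$2K\delta_w$ for $|\cdot|_w$. Hence $\bigwedge^k(I+F_w)-I$ has norm at most $4dK\delta_w$ for $|\cdot|_w$, and at most
$4dK^2\delta_w$ for $\|\cdot\|_w$. These bounds sum to at most $1/4$ along a path. Let $\Pi_w$ also denote its
exterior powers, and write $\omega_k=e_1\wedge\dots\wedge e_k$. Since the norms $\|\cdot\|_w$ decrease, it follows that
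\[
 \|\Pi_w\omega\|_w\le\tfrac32\|\Pi_x\omega\|_x\quad(v\preceq x\preceq w),\qquad
 \|\Pi_w\omega_k-\omega_k\|_w\le\tfrac12 .
\]
Therefore $\frac12\le n_w(\Pi_w\omega_k)\le\frac32$, and
\[
 \frac{|\omega|'_w}{|\omega_k|'_w}\le3K\,n_x(\Pi_x\omega)\le\frac{9K}2\,\frac{|\omega|'_x}{|\omega_k|'_x}.
\]

For $i\in I'$ and $w=w_i$, put
$\xi'_i(\pi)=\xi_i(\Pi_w\pi)-\xi_i(H_w)\chi'_w(\Pi_w\pi)$, so that $\xi_i'(e)=0$.
Let $\cE'$ be formed with the new norms and functionals. If $P_v=0$ and $P_w=\Pi_wP'_w$, then
\[
 \Pi_w\Delta_wP'=\Delta_wP-\chi_w(P_{w^-})\Delta_wH,\qquad
 \xi_i'(P'_{w})=\xi_i(P_w)-\chi'_w(P_w)\xi_i(H_w).
\]
By \eqref{len-eq}, both $|\chi_w(P_{w^-})|$ and $|\chi'_w(P_w)|$ are at most
$2\varepsilon r\max_x|\Delta_xP|_x$. In view of \eqref{H-cnd},
\[
 |\cE'_S(P',b)-\cE_S(P,b)|\le2\eta\,\cE_S(P,b)\le\tfrac12\cE_S(P,b)\qquad\text{for all }S\subset I'.
\]
The primed problem descends to $\bar V$. We solve it there by the induction hypothesis and lift the solution. This
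proves the claim, with constant $2\cdot C(d-1,5K)\cdot\frac32=C_1$.

It remains to derive \eqref{H-cnd} from \eqref{h-cnd}. Replace all $\xi_i$ by $\lambda\xi_i$, where $0<\lambda\le1$;
this preserves \eqref{h-cnd}. Consider the assertion that some $H$ has $H_v=h$ and
$\cE_{I'}(H,0)\le C_1/r$ for these functionals. For small $\lambda$ it holds with $H\equiv h$. If it holds for
$\lambda/2$, then \eqref{H-cnd} holds for $\lambda$, so the claim is available for $\lambda$. Apply it to the data
$b_i=-\lambda\xi_i(h)$, which have $\|b\|_{N_0}\le1/r$ by \eqref{h-cnd}. If $P$ is the solution, then $H=h+P$ shows the
assertion for $\lambda$. Finitely many doublings lead to $\lambda=1$.

\smallskip
\emph{Step 2: reduction to the direction of $e$.}
For $\beta\in\R^I$ supported in $I_v$ put
\[
 \xi_\beta=\sum_i\beta_i\xi_i,\qquad
 c_v(\beta)=\sum_i|\beta_i|+\sum_{w\succ v}\Bigl|\sum_{i\in I_w}\beta_i\xi_i\Bigr|_w^* .
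\]
Summation by parts gives
$\sum_i\beta_i\xi_i(P_{w_i})=\xi_\beta(P_v)+\sum_{w\succ v}\sum_{i\in I_w}\beta_i\xi_i(\Delta_wP)$.
So by duality, for $S\subset I_v$, $\pi\in V$ and a subspace $U\subset V$,
\begin{equation}\label{dual-eq}
 \min_{P_v\in\pi+U}\cE_S(P,b)=\max\{\,\beta\cdot b-\xi_\beta(\pi)\mid
 \supp\beta\subset S,\ c_v(\beta)\le1,\ \xi_\beta|_U=0\,\}.
\end{equation}

Let $v\in T$ and $S\subset I_v$ with $\#S\le N_2$. The $\beta$ supported in $S$ with $c_v(\beta)\le1$ and $\xi_\beta(e)=0$
form the unit ball of a normed space. Pick finitely many of them whose convex hull contains the ball of radius $1/2$.
Regard each as an observation on $\bar V$, placed at $v$, with functional $\xi_\beta$ and datum $\beta\cdot b$.

Any $N_0$ of the new observations involve at most $N$ old ones, so the new data have $N_0$-norm at most $\|b\|_N$.
By induction and lifting we get a field $P^0$, linear in $b$, with $P^0_o=0$, such that all $|\Delta_wP^0|_w$ are at most $C\|b\|_N$. The same
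bound holds for $|\beta\cdot b-\xi_\beta(P^0_v)|$ when $\beta$ is in one of the balls.

It suffices to solve the problem for the data $b_i-\xi_i(P^0_{w_i})$, which we call $b$ from now on. Let $\Lambda$ be a
sufficiently large constant times the $N$-norm of the original data. Summation by parts and \eqref{dual-eq} yield:
\begin{equation}\label{star-eq}
\begin{gathered}
 \text{for $v\in T$ and $S\subset I_v$ with $\#S\le N_2$, there is a field $P$ on $T_v$ with}\\
 \cE_S(P,b)\le\Lambda,\qquad P_v\in\R e,\qquad\text{and $P_v=0$ if $v=o$.}
\end{gathered}
\end{equation}
(For $v=o$ this comes directly from the definition of $\|b\|_N$.)

\smallskip
\emph{Step 3: the local scales.}
Put $r(o)=0$. For $v\ne o$, let $r(v)\in\,]0,\infty]$ be the minimum of $c_v(\beta)$ over the $N_1$-sparse $\beta$
supported in $I_v$ for which $\xi_\beta(e)=1$ and $\|\xi_\beta\|_v^*\le1/\eta$. For such $\beta$ and $x\preceq v$,
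\eqref{len-eq} gives
\begin{equation}\label{carry-eq}
 c_x(\beta)\le c_v(\beta)+\ell(x,v)/\eta .
\end{equation}
In particular $r(x)\le r(v)+\ell(x,v)/\eta$. Hence
\[
 \rho(v)=\min_{x\preceq v}\bigl(r(x)+\ell(x,v)/\eta\bigr)
\]
satisfies $|\rho(v)-\rho(w)|\le\ell(v,w)/\eta$ for $v\preceq w$. Moreover $\rho(v)\le r(v)$, and
$0<\rho(v)<\infty$ for $v\ne o$.

Let the minimum defining $\rho(v)$ be attained at $\hat v$. Let $\beta^v$ be a minimiser for $r(\hat v)$, with $\beta^v=0$ if $\hat v=o$,
and put $y_v=\beta^v\cdot b$. Then
\begin{equation}\label{y-eq}
 |y_v-y_w|\le\Lambda\bigl(\rho(v)+\rho(w)+\ell(v,w)/\eta\bigr)\qquad(v\preceq w).
\end{equation}
In fact, let $x$ be the one of $\hat v$, $\hat w$ that is closer to the root. Apply \eqref{star-eq} at $x$ to
$\supp\beta^v\cup\supp\beta^w$, and write $P_x=ze$. Then $|y_v-z|\le\Lambda c_x(\beta^v)$, and likewise for $w$.
Now use \eqref{carry-eq}, noting that the path between $\hat v$ and $\hat w$ has length at most
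$\ell(\hat v,v)+\ell(v,w)+\ell(\hat w,w)$.

Next we show that Step 1 applies at every $v\ne o$ with $r=\rho(v)$. Let $\mathcal U$ be the convex hull of the $\xi_\beta$
with $\beta$ being $N_0$-sparse, supported in $I_v$, and $c_v(\beta)\le1$. By Carath\'eodory's theorem, every $\xi\in\mathcal U$ equals
$\xi_\beta$ for an $N_1$-sparse $\beta$ with $c_v(\beta)\le1$. Thus
\[
 \xi(e)-\eta\|\xi\|_v^*\le1/\rho(v)\qquad(\xi\in\mathcal U),
\]
for otherwise $\beta/\xi(e)$ would show that $r(v)<\rho(v)$. By the minimax theorem there is an $h$ with
$\|h-e\|_v\le\eta$ and $\xi(h)\le1/\rho(v)$ for all $\xi\in\mathcal U$. As $\mathcal U$ is symmetric, \eqref{dual-eq} gives \eqref{h-cnd}.

\smallskip
\emph{Step 4: starting values.}
Fix $v\ne o$, and consider the following conditions $\xi(\pi)=\kappa$ on $\pi\in V$:
\begin{itemize}
\item $\xi=\xi_\beta$ and $\kappa=\beta\cdot b$, where $\beta$ is $N_0$-sparse, supported in $I_v$, and $c_v(\beta)\le1$;
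\item $\|\xi\|_v^*\le1/\rho(v)$ and $\kappa=y_v\xi(e)$.
\end{itemize}
Any $d+1$ of them can be met with errors at most $\Lambda$. Namely, apply \eqref{star-eq} at $\hat v$ to the
supports involved together with $\supp\beta^v$, and take $\pi=P_v$. If $P_{\hat v}=ze$, then $|z-y_v|\le\Lambda r(\hat v)$, so
$\|\pi-y_ve\|_v\le\Lambda\rho(v)$ by \eqref{len-eq}.

Choose $d$ of the conditions whose functionals have maximal absolute determinant, and let $\zeta_v$ solve these exactly.
The choice is independent of $b$, so $\zeta_v$ is linear in $b$. By Cramer's rule, any other functional in the list is a
combination of the chosen ones with coefficients in $[-1,1]$. Comparing $\zeta_v$ with the $\pi$ that belongs to these
$d+1$ conditions, we see that $\zeta_v$ meets every condition with error at most $(d+1)\Lambda$.

Let $R_v=\{w\succeq v\mid\ell(v,w)\le\varepsilon\rho(v)\}$. By \eqref{dual-eq}, the data $b_i-\xi_i(\zeta_v)$ on $R_v$ have
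$N_0$-norm at most $(d+1)\Lambda$. Apply Step 1 and add $\zeta_v$. This gives a field $P^v$ on $R_v$, linear in $b$, whose increments and
observation errors are at most $C\Lambda$, and for which
\begin{equation}\label{near-eq}
 \|P^v_w-y_ve\|_w\le C\Lambda\rho(v)\qquad(w\in R_v).
\end{equation}
For the root we take $R_o=\{o\}$ and $P^o_o=0$; observations at $o$ have errors at most $\Lambda$ by \eqref{star-eq}.

\smallskip
\emph{Step 5: patching.}
For $w\ne o$ put $\vartheta_w=\min\bigl(1,2\ell_w/(\varepsilon\rho(w))\bigr)$, and let
$\tau(w)=\sum_{o\prec x\preceq w}\vartheta_x$. Given $\lambda\in[0,1[\,$, call $w$ a \emph{cut} if $w=o$ or
$\lfloor\tau(w)+\lambda\rfloor>\lfloor\tau(w^-)+\lambda\rfloor$. For $w\ne o$ this happens for a set of $\lambda$ of measure $\vartheta_w$.

If $v$ is the last cut on the path to $w$, then $w\in R_v$. Indeed, if $v\ne w$ then
$\sum_{v\prec x\preceq w}\vartheta_x<1$, which gives
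$\ell(v,w)<\frac\varepsilon2(\rho(v)+\ell(v,w)/\eta)$; and $\varepsilon\le\eta/2$. So we can define $P^\lambda_w=P^v_w$.
All observation errors of $P^\lambda$ are at most $C\Lambda$, and so are its increments at vertices that are not cuts.

Let $w\ne o$ be a cut and $v$ the preceding one. Then $\ell(v,w)\le\varepsilon\rho(v)+\ell_w$ and
$\rho(v)\le\rho(w)+\ell(v,w)/\eta$, whence $\rho(v)+\ell(v,w)\le C(\rho(w)+\ell_w)$. By \eqref{y-eq} and
\eqref{near-eq},
\[
 \|\Delta_wP^\lambda\|_w\le C\Lambda(\rho(w)+\ell_w).
\]
Since $\vartheta_w(\rho(w)+\ell_w)\le C\ell_w$, it follows from \eqref{len-eq} that the field
$P=\int_0^1P^\lambda\,d\lambda$ has $|\Delta_wP|_w\le C\Lambda$ for all $w\ne o$. It is linear in $b$ and
has $P_o=0$ and $\cE_I(P,b)\le C\Lambda$.
\end{proof}

\subsection{From weighted estimates to sparse norms}
We need the following theorem of de Carli Silva, Harvey and Sato \cite{CHS}, which extends that of Batson,
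Spielman and Srivastava \cite{BSS} to matrices of arbitrary rank.

\begin{thm}\label{chs-thm}
Let $B_i$ be finitely many positive semidefinite matrices of order $M$, and let $0<\varepsilon<1$. There are
$w_i\ge0$, of which at most $CM/\varepsilon^2$ are non-zero, such that
$\sum B_i\le\sum w_iB_i\le(1+\varepsilon)\sum B_i$ as quadratic forms. The constant $C$ is absolute.
\end{thm}

Let $\cX\subset\R^M$ be a subspace and $A\colon\cX\to Y$ a linear surjection. For $1<p<\infty$, give $Y$ the norm
\[
 \|f\|=\min\{\,\|z\|_p\mid z\in\cX,\ Az=f\,\}.
\]
Let $(Y_S^*)$ be a finite family of subspaces of $Y^*$; their elements are called \emph{local} functionals.
For $t\in\,]0,\infty[\,^M$ and $\mu\in Y^*$ put
\[
 \|\mu\|_t=\max\{\,\mu(Az)\mid z\in\cX,\ |z|\le t\,\}.
\]
We say that $f$ is \emph{$t$-admissible} if $|\mu(f)|\le\|\mu\|_t$ for all local $\mu$. By separation, this means that
for each $S$ there is a $z\in\cX$ with $|z|\le t$ such that $f-Az$ is annihilated by $Y_S^*$.

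\begin{thm}\label{sparse-thm}
Suppose that for every $t\in\,]0,\infty[\,^M$ there are a linear right-inverse $R_t\colon Y\to\cX$ of $A$ and a vector
$t'$ with $\|t'\|_p\le C_0\|t\|_p$, such that $|R_tf|\le t'$ for all $t$-admissible $f$. Then there are at most $CM$
local functionals $\tilde\mu_i$ with
\[
 C^{-1}\|f\|^p\le\sum_i|\tilde\mu_i(f)|^p\le C\|f\|^p\qquad(f\in Y),
\]
where $C$ depends only on $p$ and $C_0$.
\end{thm}

\begin{proof}
\emph{Step 1: removal of the weight.}
Consider families $\phi=(\phi_{k,S})$ of vectors in $\R^M$, indexed by $1\le k\le M$ and $S$, with two properties:
\begin{itemize}
\item $\phi_{k,S}\cdot z=\mu_{k,S}(Az)$ for all $z\in\cX$, with $\mu_{k,S}\in Y_S^*$;
\item $(Rf)_k=\sum_S\mu_{k,S}(f)$ defines a right-inverse $R\colon Y\to\cX$ of $A$.
\end{itemize}
They form an affine space $\Phi$. To $\phi\in\Phi$ we attach the matrix with entries
$\Gamma(\phi)_{kl}=\sum_S|\phi_{k,S}(l)|$.

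For each $t>0$ there is a $\phi\in\Phi$ with $\Gamma(\phi)t\le t'$. Indeed, by the bipolar theorem, the $k$-th
coordinate of $R_t$ is a sum $\sum_S\mu_{k,S}$ with $\mu_{k,S}\in Y_S^*$ and $\sum_S\|\mu_{k,S}\|_t\le t'_k$. By the Hahn--Banach theorem,
$\mu_{k,S}\circ A$ extends to a vector $\phi_{k,S}$ with $|\phi_{k,S}|\cdot t=\|\mu_{k,S}\|_t$.

Let $\mathcal W$ be the set of matrices $W$ with $0\le W_{kl}\le\sigma_kt_l$ for some $\sigma,t\ge0$ that satisfy
$\|\sigma\|_{p'}\le1$ and $\|t\|_p\le1$. It is compact. It is also convex: by H\"older's inequality a convex combination
$\sum\lambda_\alpha W^\alpha$ is dominated by means of
\[
 \sigma=\Bigl(\sum_\alpha\lambda_\alpha(\sigma^\alpha)^{p'}\Bigr)^{1/p'},\qquad
 t=\Bigl(\sum_\alpha\lambda_\alpha(t^\alpha)^p\Bigr)^{1/p}.
\]
The pairing $\sum_{k,l}\Gamma(\phi)_{kl}W_{kl}$ is convex in $\phi$ and linear in $W$. Its maximum over $\mathcal W$ is the
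norm of $\Gamma(\phi)$ on $\ell_p$. For each $W$ its infimum over $\Phi$ is at most $C_0$, by the above and a small increase of $t$.
The minimax theorem \cite{Sion} therefore gives a single $\phi\in\Phi$ for which $\Gamma=\Gamma(\phi)$ has norm less than $2C_0$ on
$\ell_p$.

\smallskip
\emph{Step 2: change of density.}
Increase the entries of $\Gamma$ slightly to get a matrix $\tilde\Gamma$ with positive entries and norm
$\Lambda\le2C_0$. Let $t\ge0$ be a unit vector at which this norm is attained, and put $y=\tilde\Gamma t>0$. The Lagrange equation is
$\tilde\Gamma^Ty^{p-1}=\Lambda^pt^{p-1}$, and it shows that $t>0$.

Write $i=(k,S)$ and $k=k(i)$, and discard the $i$ with $\phi_i=0$. With $\lambda_i=|\phi_i|\cdot t/y_{k(i)}$ we have
\begin{equation}\label{schur-eq}
 \sum_{k(i)=k}\lambda_i\le1,\qquad\sum_i|\phi_i(l)|\,y_{k(i)}^{p-1}\le\Lambda^pt_l^{p-1}
 \qquad\text{for all }k,l .
\end{equation}
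For $q\ge1$ and $z\in\R^M$, H\"older's inequality gives
\begin{equation}\label{hold-eq}
 |\phi_i\cdot z|^q\le(\lambda_iy_{k(i)})^{q-1}\sum_l|\phi_i(l)|\,|z_l|^qt_l^{1-q}.
\end{equation}
We use the norms
\[
 \|z\|_{q,t}=\Bigl(\sum_l|z_l/t_l|^q\,t_l^p\Bigr)^{1/q},\qquad
 \|\zeta\|_{q,y}=\Bigl(\sum_k|\zeta_k/y_k|^q\,y_k^p\Bigr)^{1/q},
\]
with maxima for $q=\infty$. For $q=p$ both are the ordinary $\ell_p$-norm.

\smallskip
\emph{Step 3: selection.}
Define linear forms on $\R^{2M}$ by
\[
 v_i(z,\zeta)=y_k^{p/2-1}\bigl(\lambda_i^{-1/2}\phi_i\cdot z+\lambda_i^{1/2}\zeta_k\bigr),\qquad k=k(i).
\]
By \eqref{schur-eq} and \eqref{hold-eq} with $q=2$,
\begin{equation}\label{v-eq}
 \sum_iv_i(z,\zeta)^2\le2\Lambda^p\|z\|_{2,t}^2+2\|\zeta\|_{2,y}^2 .
\end{equation}
Let $B_i$ be the matrix of order $4M$ with three diagonal blocks. The first is the matrix of $v_i^2$. The second has
$\lambda_i$ in the place $(k(i),k(i))$ and zeros elsewhere. The third is diagonal with entries
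$|\phi_i(l)|y_{k(i)}^{p-1}$.

Theorem~\ref{chs-thm} gives weights $w_i\ge0$, at most $CM/\varepsilon^2$ of them non-zero, such that
\begin{equation}\label{w-eq}
 \sum_{k(i)=k}w_i\lambda_i\le2,\qquad
 \sum_iw_i|\phi_i(l)|\,y_{k(i)}^{p-1}\le2\Lambda^pt_l^{p-1},\qquad
 0\le\sum_i(w_i-1)v_i^2\le\varepsilon\sum_iv_i^2 .
\end{equation}
Consider the operator $(\Theta z)_k=\sum_{k(i)=k}(w_i-1)\,\phi_i\cdot z$, from $\|\cdot\|_{q,t}$ to $\|\cdot\|_{q,y}$.
By \eqref{schur-eq} and \eqref{w-eq}, its norm is at most $3$ for $q=\infty$ and at most $3\Lambda^p$ for $q=1$. Moreover,
\[
 4\sum_k(\Theta z)_k\,\zeta_k\,y_k^{p-2}=\sum_i(w_i-1)\bigl(v_i(z,\zeta)^2-v_i(z,-\zeta)^2\bigr).
\]
So by \eqref{v-eq} its norm for $q=2$ is at most $\varepsilon(\Lambda^p+1)$. Since $1<p<\infty$, the Riesz--Thorin theorem
allows us to fix $\varepsilon=\varepsilon(p,C_0)$ such that $\|\Theta z\|_p\le\frac12\|z\|_p$ for all $z$.

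\smallskip
\emph{Step 4: the formula.}
For $w_i\ne0$ put $\tilde\mu_i=(w_i\lambda_i)^{1/p}\mu_i/\lambda_i$. Given $f$, take $z\in\cX$ with $Az=f$ and
$\|z\|_p=\|f\|$. Then $\mu_i(f)=\phi_i\cdot z$, so \eqref{hold-eq} with $q=p$ and \eqref{w-eq} give
\[
 \sum_i|\tilde\mu_i(f)|^p\le\sum_l|z_l|^pt_l^{1-p}\sum_iw_i|\phi_i(l)|\,y_{k(i)}^{p-1}\le2\Lambda^p\|f\|^p .
\]
Conversely, $(Rf)_k=\sum_{k(i)=k}w_i\mu_i(f)-(\Theta z)_k$. By H\"older's inequality and \eqref{w-eq},
\[
 \Bigl|\sum_{k(i)=k}w_i\mu_i(f)\Bigr|^p\le2^{p-1}\sum_{k(i)=k}|\tilde\mu_i(f)|^p .
\]
Hence $\|f\|\le\|Rf\|_p\le2(\sum_i|\tilde\mu_i(f)|^p)^{1/p}+\frac12\|f\|$, and the last term can be absorbed.
\end{proof}

\section{Proofs}\label{prfs-sect}

We return to the notation of Section~\ref{not-ssect}. Thus $d=\dim V=m_1\cdots m_n$, and $N=N(d)$ is taken from
Theorem~\ref{tree-thm}. Until the end of Section~\ref{main-ssect} constants depend only on $\vec m$ and $p$, and $E$ is finite and non-empty.

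\subsection{Majorants and local polynomials}
Fix $r$ with $\max(1,|\vec a|/s)<r<p$. Let $0\le g\in L_p(\Rn)$, $g\ne0$. For $Q\in\cD_j$ put
\[
 g_Q=\sup_{B\supset Q}\Bigl(\frac1{|B|}\int_Bg^r\,dx\Bigr)^{1/r},\qquad t_Q=2^{-js}g_Q>0,
\]
where $B$ runs through all boxes containing $Q$. Let $\mathcal M$ be the maximal operator over all boxes. It is bounded on $L_q$
for $q>1$, so $G=(\mathcal Mg^r)^{1/r}$ satisfies $\|G\|_p\le C\|g\|_p$.

By enlarging the boxes $B$ one finds that $g_Q\le CG$ on $Q^*$. In the same way, if $Q^*\cap R^*\ne\emptyset$ and $j_R\ge j_Q$, then
$C^{-1}g_Q\le g_R\le C2^{(j_R-j_Q)|\vec a|/r}g_Q$. With $\delta=s-|\vec a|/r>0$, such boxes therefore satisfy
\begin{equation}\label{t-eq}
 t_R\le C2^{-\delta(j_R-j_Q)}t_Q,\qquad\text{and}\quad t_R\sim t_Q\ \text{ if }j_R-j_Q\le1 .
\end{equation}

\begin{lem}\label{loc-lem}
Let $u\in\W$ with $|Du|\le g$. There are $P_Q\in V$, for all grid boxes $Q$, such that
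\begin{itemize}
\item[(i)] $|P_Q|_Q\le Ct_Q$ if $j_Q=0$;
\item[(ii)] $|P_R-P_Q|_R\le Ct_R$ if $Q^*\cap R^*\ne\emptyset$ and $0\le j_R-j_Q\le1$;
\item[(iii)] $|P_Q(x)-u(x)|\le Ct_Q$ for $x\in Q^*$.
\end{itemize}
\end{lem}

\begin{proof}
Let $P_Q$ be the orthogonal projection of $u$ onto $V$ in $L_2(Q)$. Then $|P_Q|_Q$ is at most a constant times the mean of
$|u|$ over $Q$, which gives (i). For (ii), use \eqref{poinc-eq} on a box $B\supset Q\cup R$ with edges comparable
to those of $R$, and recall that the projections reproduce $V$. For (iii), let $R_j\in\cD_j$ contain $x$. Since $u$ is continuous,
$P_{R_j}(x)\to u(x)$. Now sum (ii) over $j\ge j_Q$ and use \eqref{t-eq}.
\end{proof}

\subsection{Full and porous boxes}
Choose $J$ so large that $Q^*$ contains at most one point of $E$ for every $Q\in\cD_J$. A box $R$ of level at most $J$ is
\emph{active} if $R^*$ meets $E$.

A box $Q\in\cD_j$ is \emph{full} if every box of $\cD_{j+j_0}$ contained in $Q$ meets $E$. Here $j_0\ge1$ is a constant, chosen by
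Markov's inequality so that
\begin{equation}\label{full-eq}
 |\pi|_Q\le C\max_{E\cap Q}|\pi|\qquad\text{for $\pi\in V$ and full $Q$}.
\end{equation}
Full boxes have levels less than $J$. An active box $R$ is \emph{porous} if $R^*$ contains a box of level $j_R$ that is not full.
The set of porous boxes is denoted by $\mathcal R$.

\begin{lem}\label{por-lem}
{\rm(i)} There are at most $2\#E$ full boxes, and the active boxes give at most $2\nu^n\#E$ different sets $E\cap R^*$.

{\rm(ii)} For all numbers $c_R\ge0$ and all $g$ as above,
\[
 \Bigl\|\sum_{R\in\mathcal R}c_R\chi_{R^*}\Bigr\|_p^p\le C\sum_{R\in\mathcal R}c_R^p|R|,\qquad
 \sum_{R\in\mathcal R}g_R^p|R|\le C\|g\|_p^p .
\]
\end{lem}

\begin{proof}
(i) A family of non-empty subsets of $E$, any two of which are nested or disjoint, has fewer than $2\#E$ members.
Different full boxes cut out different subsets, since a full box has points of $E$ in each of its subboxes of the next level.
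This gives the first bound.

For the second we use the argument of the three lattice theorem \cite{LeNa}. As $\nu$ is odd, the intervals
$2^{-l}[i,i+\nu[\,$ can be sorted according to the residue of $2^{-l}i$ modulo $\nu$. In each class, the intervals with a given $l$ tile the line,
and the tiling for $l+1$ refines that for $l$. So the boxes $R^*$ fall into $\nu^n$ classes, in each of which any two
are nested or disjoint.

(ii) For $R\in\mathcal R$ choose a box $B_R\subset R^*$ of level $j_R+j_0$ that misses $E$. Let $Z_R$ be the concentric box
with edges half as long, so that $|Z_R|\sim|R|$. If $Z_R$ meets $Z_{R'}$, then $j_{R'}-j_R$ is bounded above. For otherwise
$(R')^*\subset B_R$, although $R'$ is active. Thus the $Z_R$ have bounded overlap.

Since $g_R\le CG$ on $Z_R$, the second inequality follows. The first follows by duality, since for $\varphi\ge0$
\[
 \sum_Rc_R\int_{R^*}\varphi\,dx\le C\sum_Rc_R\int_{Z_R}\mathcal M\varphi\,dx
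 \le C\Bigl(\sum_Rc_R^p|R|\Bigr)^{1/p}\|\varphi\|_{p'} .\qedhere
\]
\end{proof}

\subsection{A model of dimension $C\#E$}
Call $f\colon E\to\R$ \emph{$g$-admissible} if for every $S\subset E$ with $\#S\le N$ there is a $u_S\in\W$ such that
$u_S=f$ on $S$ and $|Du_S|\le g$ almost everywhere.

\begin{prop}\label{model-prop}
There are $M\le C\#E$ functions $\psi_1,\dots,\psi_M\in L_p(\Rn;\R^{n+1})$ such that
\begin{equation}\label{upper-eq}
 \Bigl\|\sum_k|z_k|\,|\psi_k|\Bigr\|_p\le C\|z\|_p\qquad(z\in\R^M),
\end{equation}
and with the following property. Let $\cX$ consist of the $z$ for which $\sum z_k\psi_k=Du$ for some $u\in\W$, and put $Az=u|_E$.
For every $g$ there are a linear right-inverse $R_g\colon\R^E\to\cX$ of $A$ and a vector $t'$ with
$\|t'\|_p\le C\|g\|_p$, such that $|R_gf|\le t'$ for all $g$-admissible $f$.
\end{prop}

\begin{proof}
\emph{Step 1: the functions $\psi_k$.}
They are of two kinds. Recall that a finite-dimensional normed space has an Auerbach basis, i.e.\ a basis of unit vectors
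whose coordinate functionals have norm one.

For a full box $Q$, let $\Omega_Q$ be the set of points for which $Q$ is the smallest full box containing them. These sets are disjoint.
Consider the $\R^{n+1}$-valued polynomials of degree at most $\nu+s$ in each variable, multiplied by $\chi_{\Omega_Q}$, as a subspace of $L_p$.
Its Auerbach basis gives the $\psi_k$ of the first kind that belong to $Q$.

Next, for $Z\subset E$ let $\mathcal R_Z=\{R\in\mathcal R\mid E\cap R^*=Z\}$. If this is non-empty, let $X_Z$ be the space of families
$\pi=(\pi_R)_{R\in\mathcal R_Z}$ in $V$, with norm
\[
 \|\pi\|_Z=\Bigl(\sum_{R\in\mathcal R_Z}\bigl(2^{j_Rs}|\pi_R|_R\bigr)^p|R|\Bigr)^{1/p}.
\]
The map $A_Z\pi=\sum_R\theta_R\pi_R|_E$ has bounded rank. Indeed, $A_Z\pi$ vanishes outside $Z$. If $R_1\in\mathcal R_Z$ has maximal level,
then $Z$ is covered by the $\nu^n$ boxes of that level in $R_1^*$, and on each of them $\sum\theta_R\pi_R$ is a polynomial of bounded degree.

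Take an Auerbach basis of the range of $A_Z$ in the quotient norm, and lift it to unit vectors $\pi^k\in X_Z$. Put
$v_k=\sum_R\theta_R\pi_R^k$. The functions $\psi_k=Dv_k$ are those of the second kind that belong to $Z$.

By Lemma~\ref{por-lem}(i) the total number $M$ is at most $C\#E$. For the first kind, \eqref{upper-eq} holds because the $\Omega_Q$
are disjoint. For the second kind it follows from \eqref{atom-eq} and Lemma~\ref{por-lem}(ii), because each $R$ occurs in boundedly many $v_k$.

\smallskip
\emph{Step 2: the tree of chains.}
A \emph{chain} of level $j$ is a sequence $\gamma=(Q_0,\dots,Q_j)$ of active boxes $Q_i\in\cD_i$, each a successor of the preceding one.
Write $Q_\gamma=Q_j$ and $c_\gamma=\prod_{i=1}^jc_{Q_{i-1}Q_i}$. The chains form a finite tree, whose root is the empty sequence.
A box with an active successor is active, so \eqref{ref-eq} gives
\begin{equation}\label{one-eq}
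 \sum_{Q_\gamma=R}c_\gamma=1\qquad\text{for every active }R .
\end{equation}

The norms $|\cdot|_\gamma=|\cdot|_{Q_\gamma}/t_{Q_\gamma}$ are $K$-ordered, with $K$ depending only on $\vec m$. To verify this,
let $e_1,\dots,e_d$ be the monomials $x^\alpha/\alpha!$ of $V$, arranged so that $\alpha\cdot\vec a$ is non-decreasing. The factors $t_Q$ are irrelevant.
Let $Q$ precede $R$ in a chain. Then $x_R\in Q^*$, so up to a constant we may use the base point $x_R$ in both $|\cdot|_Q$ and $|\cdot|_R$.

The polynomials $(x-x_R)^\alpha/\alpha!$ are then orthogonal for both norms, with lengths $2^{-j\alpha\cdot\vec a}$ for $j=j_Q$ and $j=j_R$, respectively.
The exterior product of the first $k$ of them is $e_1\wedge\dots\wedge e_k$, since translation only adds earlier monomials. Among all
products of $k$ of them, this one has the smallest sum of the numbers $\alpha\cdot\vec a$. So the quotient of any of these products'
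lengths by its length is non-increasing in $j$, as required.

At each chain $\gamma$ of level $J$ we place one observation. If $x$ is the point of $E\cap Q_\gamma^*$, its functional is
$\pi\mapsto\pi(x)/t_{Q_\gamma}$ and its datum is $f(x)/t_{Q_\gamma}$. If $f$ is $g$-admissible, then these data have $\|b\|_N\le C$. Indeed, $N$ observations
involve a set $S$ of at most $N$ points, and one can use the field $\gamma\mapsto P_{Q_\gamma}$ given by Lemma~\ref{loc-lem} for $u_S$.

Theorem~\ref{tree-thm} now gives a field $(P_\gamma)$ that is linear in $f$. At level $J$ we add the constant $f(x)-P_\gamma(x)$ to $P_\gamma$, so that
$P_\gamma(x)=f(x)$ exactly. From now on, identities hold for all $f$, while estimates refer to $g$-admissible $f$. We have
\[
 |\Delta_\gamma P|_{Q_\gamma}\le Ct_{Q_\gamma}\qquad\text{for all chains }\gamma .
\]
If $x\in E\cap Q_\gamma^*$, then $\gamma$ can be prolonged to level $J$ by boxes $R$ with $x\in R^*$. So by \eqref{t-eq},
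\begin{equation}\label{fit-eq}
 |P_\gamma(x)-f(x)|\le Ct_{Q_\gamma}\qquad(x\in E\cap Q_\gamma^*).
\end{equation}

\smallskip
\emph{Step 3: an extension of $f$.}
For active $R$ and $0\le j\le J$ put
\[
 \pi_R=\sum_{Q_\gamma=R}c_\gamma\Delta_\gamma P,\qquad u_j=\sum_{R\text{ active},\ j_R\le j}\theta_R\pi_R .
\]
Then $|\pi_R|_R\le Ct_R$ by \eqref{one-eq}. Let $x$ be a point such that all $R\in\cD_j$ with $\theta_R(x)\ne0$ are active.
By \eqref{ref-eq} the same is then true at all lower levels, and induction on $j$ gives
\begin{equation}\label{tele-eq}
 u_j(x)=\sum_{\gamma\text{ of level }j}c_\gamma\theta_{Q_\gamma}(x)P_\gamma(x),\qquad
 \sum_{\gamma\text{ of level }j}c_\gamma\theta_{Q_\gamma}(x)=1 .
\end{equation}
In particular $u_J=f$ on $E$.

Let $Q\in\cD_j$ be full. Every $R\in\cD_j$ for which $R^*$ meets $Q$ has $R^*\supset Q$, so it is active and \eqref{tele-eq} holds on $Q$.
By \eqref{fit-eq} and \eqref{full-eq}, any two of the polynomials $P_\gamma$ that occur there differ by at most $Ct_Q$ in $|\cdot|_Q$.
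Subtract one of them in \eqref{tele-eq}; it is annihilated by each $\partial_k^{m_k}$. Then \eqref{atom-eq} and \eqref{one-eq} give
$|\partial_k^{m_k}u_j|\le Cg_Q$ on $Q$. Also $|u_j|\le C\sum_i2^{-is}G$ everywhere. Hence
\begin{equation}\label{Q-eq}
 |Du_j|\le CG\qquad\text{on every full }Q\in\cD_j .
\end{equation}

Split $u_J=u'+u''$, where $u''=\sum_{R\in\mathcal R}\theta_R\pi_R$. If $R$ is active but not porous, then $R^*$ is a union of full boxes of level $j_R$.
So $Du'$ vanishes outside the full boxes. Moreover, if $Q\in\cD_j$ is full, only terms of level at most $j$ contribute to $Du'$ on $\Omega_Q$.
Thus $Du'$ agrees on $\Omega_Q$ with a polynomial of degree at most $\nu+s$ in each variable, and there
\[
 Du'=Du_j-\sum_{R\in\mathcal R,\ j_R\le j}D(\theta_R\pi_R).
\]
By \eqref{Q-eq} and \eqref{atom-eq},
\[
 |Du'|\le C\tilde G,\qquad\tilde G=G+\sum_{R\in\mathcal R}g_R\chi_{R^*},
\]
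and $\|\tilde G\|_p\le C\|g\|_p$ by Lemma~\ref{por-lem}(ii).

\smallskip
\emph{Step 4: the coordinates.}
We have seen that $Du'=\sum z_k\psi_k$, with the sum over the functions of the first kind. If $\psi_k$ belongs to $Q$, then
\[
 |z_k|\le t'_k:=C\|\tilde G\chi_{\Omega_Q}\|_p .
\]
For each $Z$, expand $A_Z(\pi_R)_{R\in\mathcal R_Z}$ in the Auerbach basis. This gives $u''=\sum z_kv_k$ on $E$, with the sum over the second kind.
If $\psi_k$ belongs to $Z$, then
\[
 |z_k|\le t'_k:=C\Bigl(\sum_{R\in\mathcal R_Z}g_R^p|R|\Bigr)^{1/p}.
\]
The function $u=u'+\sum z_kv_k$ lies in $\W$, equals $f$ on $E$, and has $Du=\sum_{k=1}^Mz_k\psi_k$. So $R_gf=z$ defines a linear
right-inverse of $A$. Finally $\|t'\|_p\le C\|g\|_p$, by Lemma~\ref{por-lem}(ii) and the disjointness of the $\Omega_Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{main-thm}}\label{main-ssect}
Take $\cX$ and $A$ from Proposition~\ref{model-prop}. Let $Y=\R^E$, and for $\#S\le N$ let $Y_S^*$ consist of the functionals supported in $S$.

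The quotient norm on $Y$ is equivalent to $\|\cdot\|_E$. In fact, $\|Az\|_E\le C\|z\|_p$ by \eqref{upper-eq}. Conversely, if
$u\in\W$ extends $f\ne0$, then $f$ is $g$-admissible for $g=|Du|$, so $\|R_gf\|_p\le C\|Du\|_p$.

Given $t\in\,]0,\infty[\,^M$, put $g=\sum t_k|\psi_k|$. Then $g\ne0$, and $\|g\|_p\le C\|t\|_p$ by \eqref{upper-eq}. If $f$ is $t$-admissible, then for each $S$
there is a $z\in\cX$ with $|z|\le t$ and $Az=f$ on $S$. The corresponding $u$ has $|Du|\le g$. Hence $f$ is $g$-admissible.

Thus $R_t=R_g$ satisfies the hypothesis of Theorem~\ref{sparse-thm}. Since $M\le C\#E$, that theorem yields \eqref{main-eq}. \qed

\subsection{Proof of Theorem~\ref{hom-thm}}
By translation and dilation we may assume that $E$ lies in the unit ball. Take $\vec m=(m,\dots,m)$. Since $1<p<\infty$, the norm of $\W$ is
equivalent to the usual Sobolev norm of order $m$. Let $\mathcal P$ be the space of polynomials of total degree less than $m$. Poincar\'e's
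inequality on a larger ball and multiplication by a cut-off function give
\[
 \|f\|_{L^{m,p}(E)}\sim\min_{\pi\in\mathcal P}\|f-\pi\|_E .
\]
Let $\mu_1,\dots,\mu_L$ be as in Theorem~\ref{main-thm}, and put $b=(\mu_k(f))_k$. Let $U\subset\R^L$ be the image of $\mathcal P|_E$ under the same map, and
let $d'=\dim U\le\dim\mathcal P$. Then $\|f\|_{L^{m,p}(E)}$ is equivalent to the $\ell_p$-distance from $b$ to $U$.

We apply Theorem~\ref{sparse-thm} once more, with $\cX=\R^L$ and $Y=\R^L/U$. The local functionals are the $(d'+1)$-sparse vectors in $U^\perp$.
Given $t$, choose $d'$ of the functionals $z\mapsto z_k/t_k$ on $U$ with maximal absolute determinant. Let $R_t$ send the class of $b$ to $b-z$, where
$z\in U$ agrees with $b$ in the chosen coordinates. By Cramer's rule,
\[
 (b-z)_k=b_k-\sum_{l\text{ chosen}}c_{kl}b_l,\qquad|c_{kl}|\,t_l\le t_k .
\]
This is a local functional with $\|\cdot\|_t\le(d'+1)t_k$. So the hypothesis holds with $t'=(d'+1)t$.

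We obtain at most $CL$ functionals of $f$, each a linear combination of at most $d'+1$ of the $\mu_k$. Their depth is at most $(d'+1)N$. \qed

\subsection{On Corollaries~\ref{inf-cor}--\ref{ker-cor}}
In Corollary~\ref{inf-cor} the supremum is at most $C\|f\|_E^p$, by Theorem~\ref{main-thm}. Conversely, if it is finite, then the restrictions of
$f$ to the $E_k$ have extensions whose norms are bounded by a constant times its $p$-th root. A subsequence converges weakly in $\W$. Point evaluations are bounded
functionals, so the limit equals $f$ on $\bigcup E_k$, and by continuity on $E$.

For Corollary~\ref{ker-cor}, note that $G_{2m}(x-y)$ is the reproducing kernel of $W^m_2(\Rn)$ in an equivalent Hilbert norm. Hence
$f^T\mathbf G^{-1}f$ is the least squared norm of an extension of $f$. The rows of $\mathbf B$ are the functionals of Theorem~\ref{main-thm} for $p=2$. \qed

\subsection{Proof of Proposition~\ref{mixed-prop}}
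Let $E$ consist of $\kappa$ consecutive integer points on the $x_k$-axis. The trace norm on $E$ is then uniformly equivalent to the $\ell_{p_k}$-norm.
The upper bound follows by using translates of a fixed bump function of product form.

For the lower bound, let $u\in W^{\vec m}_{\vec p}=F^{s,\vec a}_{\vec p,2}$ have norm one. By \cite[Prop.~2.10, Lem.~3.6, Cor.~3.9]{JS}, the restriction of
its $j$-th Littlewood--Paley block to the axis has $L_{p_k}$-norm at most $C2^{-j(s-\sum_{i\ne k}a_i/p_i)}$. This restriction has spectrum in
$|\xi_k|\le C2^{ja_k}$. So by the Plancherel--P\'olya inequality its values at the integers have $\ell_{p_k}$-norm at most
$C2^{-j(s-\sum_ia_i/p_i)}$, and these bounds are summable over $j$.

Now let $f$ take independent random values $\pm1$ on $E$. If $\mu$ has depth at most $N$, then the expectation of $|\mu(f)|^r$ is equivalent to
$\sum_x|\mu(\chi_{\{x\}})|^r$, with constants depending on $N$ and $r$. Summing over the functionals in the assumed formula, we find
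$\kappa^{r/p_k}\sim\kappa$ for all $\kappa$. Hence $p_k=r$. \qed

\section{Final Remarks}\label{finl-sect}

The proof gives $N(d)=2(d+1)N(d-1)^2$ with $N(0)=1$. This bound is independent of $p$, but it is far from the optimal value six that is known for
$L^{2,p}(\R^2)$, $p\ne2$. The constant $C$ obtained here deteriorates as $p$ approaches an endpoint of the range \eqref{p-cnd}.

The functionals come from a minimax argument on a very large tree, and we make no claim about the cost of finding them. Once they are known, the trace
norm of any $f$ is evaluated, up to a constant factor, in $C\#E$ operations, and each term refers directly to the data.

The operator $R$ found in the proof of Theorem~\ref{sparse-thm} is bounded, and so it leads to a linear right-inverse of the trace. By \cite{FIL2} such an
operator cannot always have bounded depth. This is the reason why the selected functionals reproduce $R$ only up to the error $\Theta$, which is then absorbed.

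Two cases of interest for parabolic problems are not treated. One is that of small $p$, where \eqref{p-cnd} fails and traces are defined only up to sets of capacity zero.
The other is that of genuinely mixed norms. Theorem~\ref{tree-thm} does not involve $p$, but the convexity of $\mathcal W$ and the change of density both use a single exponent.
By Proposition~\ref{mixed-prop}, a formula for mixed norms would have to use a sequence norm other than that of $\ell_r$. Whether such a formula exists
on all sets is left open.

\begin{thebibliography}{99}

\bibitem{BSS} J.~Batson, D.~A. Spielman and N.~Srivastava, \emph{Twice-Ramanujan sparsifiers},
SIAM J. Comput. \textbf{41} (2012), 1704--1721.

\bibitem{CHS} M.~K. de Carli Silva, N.~J.~A. Harvey and C.~M. Sato, \emph{Sparse sums of positive semidefinite matrices},
ACM Trans. Algorithms \textbf{12} (2016), no.~1, Art.~9.

\bibitem{Fe05} C.~Fefferman, \emph{A sharp form of Whitney's extension theorem},
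Ann. of Math. \textbf{161} (2005), 509--577.

\bibitem{Fe09} C.~Fefferman, \emph{Fitting a $C^m$-smooth function to data, III},
Ann. of Math. \textbf{170} (2009), 427--441.

\bibitem{FIL} C.~Fefferman, A.~Israel and G.~K. Luli, \emph{Sobolev extension by linear operators},
J. Amer. Math. Soc. \textbf{27} (2014), 69--145.

\bibitem{FIL2} C.~Fefferman, A.~Israel and G.~K. Luli, \emph{The structure of Sobolev extension operators},
Rev. Mat. Iberoam. \textbf{30} (2014), 419--429.

\bibitem{FS} C.~Fefferman and P.~Shvartsman, \emph{Sharp finiteness principles for Lipschitz selections},
Geom. Funct. Anal. \textbf{28} (2018), 1641--1705.

\bibitem{Isr} A.~Israel, \emph{A bounded linear extension operator for $L^{2,p}(\R^2)$},
Ann. of Math. \textbf{178} (2013), 183--230.

\bibitem{JS} J.~Johnsen and W.~Sickel, \emph{On the trace problem for Lizorkin--Triebel spaces with mixed norms},
Math. Nachr. \textbf{281} (2008), 669--696.

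\bibitem{LN} J.~R. Lee and A.~Naor, \emph{Extending Lipschitz functions via random metric partitions},
Invent. Math. \textbf{160} (2005), 59--95.

\bibitem{LeNa} A.~K. Lerner and F.~Nazarov, \emph{Intuitive dyadic calculus: the basics},
Expo. Math. \textbf{37} (2019), 225--265.

\bibitem{Pis} G.~Pisier, \emph{Complex interpolation and regular operators between Banach lattices},
Arch. Math. \textbf{62} (1994), 261--269.

\bibitem{Sh09} P.~Shvartsman, \emph{Sobolev $W^1_p$-spaces on closed subsets of $\R^n$},
Adv. Math. \textbf{220} (2009), 1842--1922.

\bibitem{Sh14} P.~Shvartsman, \emph{Sobolev $L^2_p$-functions on closed subsets of $\R^2$},
Adv. Math. \textbf{252} (2014), 22--113.

\bibitem{Sh21} P.~Shvartsman, \emph{Extension criteria for homogeneous Sobolev spaces of functions of one variable},
Rev. Mat. Iberoam. \textbf{37} (2021), 361--414.

\bibitem{Sion} M.~Sion, \emph{On general minimax theorems}, Pacific J. Math. \textbf{8} (1958), 171--176.

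\bibitem{Wei} L.~Weis, \emph{Integral operators and changes of density},
Indiana Univ. Math. J. \textbf{31} (1982), 83--96.

\bibitem{YYZ} D.~Yang, W.~Yuan and Y.~Zhao, \emph{Planar Sobolev extension and trace},
preprint (2026), arXiv:2612.16956.

\end{thebibliography}

\end{document}
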